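\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bC}{\overline{C}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{\huge \bf Generic self-similar blow-up for the supercritical quasilinear reaction-diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that backward self-similarity is the generic form of finite time blow-up for the equation
$$
u_t=\Delta u^m+u^p,
$$
for every $m>1$, every dimension $N\geq1$ and all sufficiently large $p$. More precisely, for an open and dense set of the non-negative data in $C_0(\real^N)$ leading to blow-up, the solution blows up at exactly one point, where it is asymptotic to a translate of one fixed, radially decreasing self-similar solution. No symmetry, monotonicity or blow-up rate is assumed. In particular, the data producing blow-up of type II are nowhere dense. The result covers all large exponents beyond the Sobolev, Joseph-Lundgren and Lepin exponents.
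\end{abstract}

\noindent {\bf Mathematics Subject Classification 2020:} 35B35, 35B40, 35B44, 35C06, 35K57, 35K65.

\smallskip

\noindent {\bf Keywords and phrases:} porous medium equation with source, generic blow-up, self-similar solutions, supercritical exponents, stability.

\section{Introduction}

This paper describes how typical non-negative solutions to the quasilinear reaction-diffusion equation
\begin{equation}\label{eq1}
u_t=\Delta u^m+u^p, \qquad x\in\real^N, \quad p>m>1,
\end{equation}
become unbounded. If $T<\infty$ is the maximal existence time of a bounded solution, its blow-up is of \emph{type I} when $(T-t)^{1/(p-1)}\|u(t)\|_\infty$ stays bounded, and of \emph{type II} otherwise.

The semilinear equation, $m=1$, serves as a guide. Below the Sobolev exponent $p_s=m(N+2)/(N-2)_+$, Giga and Kohn \cite{GK85,GK87,GK89} proved that blow-up is of type I and that the rescaled solution tends to a constant. For $p>p_s$ there are many other behaviors, including radial and non-radial blow-up of type II \cite{HV94,Co17,dPMWZ}. It is then natural to ask which behavior is \emph{generic}. For $m=1$, this was answered by Herrero and Vel\'azquez \cite{HV92} in one dimension, and Matano and Merle \cite{MM11} proved that type I is generic among radial solutions in the supercritical range.

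\medskip

\noindent \textbf{Backward self-similar solutions.} For $m>1$, the expected patterns are the solutions
\begin{equation}\label{SSS}
u(x,t)=(T-t)^{-\alpha}f\big(|x|(T-t)^{-\beta}\big), \qquad \alpha=\frac1{p-1}, \quad \beta=\frac{p-m}{2(p-1)},
\end{equation}
with a non-constant profile $f$ satisfying
\begin{equation}\label{SSODE}
(f^m)''+\frac{N-1}{\xi}(f^m)'-\alpha f-\beta\xi f'+f^p=0, \qquad f'(0)=0.
\end{equation}
Such profiles are studied in \cite[Chapter IV]{S4} and \cite{IS2} for $p<p_s$. For $p>p_s$, Galaktionov and V\'azquez \cite{GV97} constructed profiles oscillating around the singular steady state $c_s|x|^{-2/(p-m)}$. They give the \emph{peaking solutions}, which can be continued after $T$; see also \cite{ISS}. This construction, due to Lepin \cite{Le90} for $m=1$, stops at an exponent $p_L$ which is finite for $N\geq11$. Iagar and S\'anchez \cite{IS} found that, when $m>1$, there are decreasing profiles beyond $p_L$, with a tail lying above the singular steady state.

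The motivation for all these constructions is to understand general solutions near their blow-up time, and much less is known about this question. Convergence to self-similar profiles has been obtained under symmetry and monotonicity assumptions by one-dimensional techniques \cite{S4,Ga95}, and stability has been investigated by formal and numerical methods \cite{S4,BCG}. Without symmetry, a detailed theory exists for $p=m$ \cite{CdPE}, where the rescaled equation is a gradient flow. For $p>m>1$ no analogue of the Giga-Kohn energy is known. We are not aware of any earlier proof that a self-similar solution describes generic blow-up for Eq. \eqref{eq1} in dimension $N\geq2$.

\medskip

\noindent \textbf{Main results.} We settle this question for all large $p$. Let $\mathcal X$ be the set of non-negative continuous functions on $\real^N$ tending to zero at infinity, with the uniform norm. Let $\mathcal B\subset\mathcal X$ be the set of data $u_0$ with $T=T(u_0)<\infty$.

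\begin{theorem}\label{th.1}
Let $m>1$ and $N\geq1$. There is $p_0=p_0(m,N)$ such that the following holds for every $p\geq p_0$.

\medskip

(a) Problem \eqref{SSODE} has a positive, strictly decreasing solution $f_*$ such that $f_*(\xi)\sim C_*\xi^{-2/(p-m)}$ as $\xi\to\infty$, where $C_*>0$, and $C_*>c_s$ if $N\geq3$. Moreover,
\begin{equation}\label{f0}
(p-1)f_*(0)^{p-1}=1+\frac{N(m-1)}{2p}+o\Big(\frac1p\Big) \qquad {\rm as} \ p\to\infty.
\end{equation}

(b) There is a set $\mathcal G\subset\mathcal B$, open in $\mathcal X$ and dense in $\mathcal B$, with the following property. If $u_0\in\mathcal G$, then $u$ has exactly one blow-up point $x_0$, is bounded outside every neighborhood of $x_0$, and
\begin{equation}\label{main}
\lim_{(x,t)\to(x_0,T)}\ \frac{u(x,t)}{(T-t)^{-\alpha}f_*\big(|x-x_0|(T-t)^{-\beta}\big)}=1.
\end{equation}
In particular, $(T-t)^{\alpha}u(x_0+(T-t)^\beta\xi,t)\to f_*(|\xi|)$ uniformly in $\real^N$ as $t\to T$, and $u(x,T)\sim C_*|x-x_0|^{-2/(p-m)}$ as $x\to x_0$. Both $T$ and $x_0$ depend continuously on $u_0\in\mathcal G$.
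\end{theorem}

Thus a profile of the kind found in \cite{IS} is stable under arbitrary small perturbations, and all the other blow-up behaviors together occur for a nowhere dense set of data. Exceptional data do exist: for $3\leq N\leq10$ there are peaking solutions for every $p>p_s$ \cite{GV97}. The profile $f_*$ is produced by our proof, and no existence result for \eqref{SSODE} is used. The number $p_0$ comes from compactness arguments and is not explicit. We claim nothing for $m<p<p_0$.

The proof has three parts. In Section \ref{sec.flat} we show that, if the blow-up rate has almost the constant of the equation $u'=u^p$, then the solution is almost flat at all small scales, and that this property is stable. In Section \ref{sec.dense} we show that this property is dense. This is the main new estimate, and it takes the place of the missing energy. Finally, in Sections \ref{sec.profile} and \ref{sec.main}, almost flat blow-up is reduced to a matrix Riccati equation. Its degenerate equilibria are excluded at the minimum points of a penalized blow-up time, by means of a concavity estimate.

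Several ingredients are adapted from earlier work. Section \ref{sec.flat} follows the strategy of Merle and Zaag \cite{MZ98}, see also \cite{FMZ}, of deducing uniform estimates and stability from Liouville theorems. Section \ref{sec.dense} combines the quantity of Aronson and B\'enilan \cite{AB} with a comparison in the spirit of Friedman and McLeod \cite{FM}; ordered families of data also underlie the generic results in \cite{MM11,CCMS}. The Hermite analysis goes back to \cite{FK,HV92,MZ98}, and the concavity argument is related to \cite{Ko}.

\section{A change of unknown. Basic identities}\label{sec.prel}

From now on $m$ and $N$ are fixed and $p$ is large. We set
$$
\theta=(m-1)\alpha=1-2\beta, \qquad \mu=m\alpha, \qquad c=1+\mu .
$$
The symbol $o(1)$ denotes a quantity bounded by a function of $p$ which tends to zero as $p\to\infty$ and does not depend on the solution. Constants $C$ are independent of $p$ and of the solution. Constants $\bC$ may depend on both.

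\subsection{The equation for the remaining time}

Let $v=u^{1-p}/(p-1)\in(0,\infty]$, which is the time that $u'=u^p$ needs to blow up starting from the value $u$. We divide $x$ by $(m\alpha^{\theta})^{1/2}$ once and for all. Then \eqref{eq1} becomes
\begin{equation}\label{eqv}
v^\theta(1+v_t)=\Delta v-c\,\frac{|\nabla v|^2}{v},
\end{equation}
which is invariant under the rescalings
\begin{equation}\label{scal}
v\mapsto\lambda^{-1}v(x_0+\lambda^\beta x,t_0+\lambda t).
\end{equation}
Set $Z(v)=(1-v^{-\mu})/\mu$, so that $Z\to\ln$ as $p\to\infty$. The functions $z=Z(v)$ and $w=v^{-\alpha}$ solve
\begin{equation}\label{eqz}
z_t=v^{-\theta}\Delta z-v^{-c}, \qquad w_t=\frac1m\Delta w^m+\alpha w^p .
\end{equation}
The self-similar variables centered at $(x_0,T)$ are
$$
y=\frac{\sqrt\beta\,(x-x_0)}{(T-t)^\beta}, \qquad s=-\ln(T-t), \qquad V=\frac{v}{T-t}, \qquad \zeta=Z(V).
$$
In these variables,
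\begin{equation}\label{eqzeta}
\zeta_s=\beta\big(V^{-\theta}\Delta\zeta-y\cdot\nabla\zeta\big)+g(\zeta), \qquad g(\zeta)=V^{-c}(V-1).
\end{equation}

We shall use the scale invariant quantities
$$
X=1+v_t, \quad P=\frac{|\nabla v|^2}{v^{1+\theta}}, \quad \Theta=X+\alpha P, \quad \Gamma=v^{-\theta}\Big(D^2v-(1+\theta)\frac{\nabla v\otimes\nabla v}{v}\Big).
$$
By \eqref{eqv}, ${\rm tr}\,\Gamma=\Theta$ and $\beta V^{-\theta}\Delta\zeta=V^{-c}X$. We also introduce the operators
$$
\cP=v\partial_t-v^{1-\theta}\big(\Delta-2c\nabla\ln v\cdot\nabla\big), \qquad \cM=\cP-cP+\theta X .
$$
Below, $v$ may depend smoothly on a parameter $h$, and $D$, $D'$ are derivatives along constant directions of the $(x,t,h)$ space. We write $n=\nabla v/|\nabla v|$ and
$$
\cE(D,D')=DD'v-\frac{Dv\,D'v}{2v}, \qquad {\rm so \ that} \qquad \cE(D,D)=2\sqrt v\,DD\sqrt v .
$$

\begin{lemma}\label{lem.id}
Let $\phi=Dv$ and $Y=\nabla\phi-\phi\nabla\ln v$. Then $\cP v=(cP-1)v$, $\cM\phi=0$, and
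\begin{align}
\cM(DDv)&=-2cv^{-\theta}|Y|^2-2\theta\phi\phi_t+\theta(1-\theta)X\frac{\phi^2}{v},\label{idS}\\
\cM\cE(D,D)&=-(2c-1)v^{-\theta}|Y|^2-\beta(1-\theta X)\frac{\phi^2}{v}+\frac\theta2(1-\theta X)\frac{\phi^2}{v}-2\theta\phi\,\cE(D,\partial_t),\label{idE}\\
\cM P&=(1+\theta-\theta\Theta)P-2|\Gamma|^2.\label{idP}
\end{align}
These identities also hold in the limit case $\alpha=\theta=0$, $\beta=1/2$, $c=1$.
\end{lemma}

\begin{proof}
The formula for $\cP v$ is \eqref{eqv}. Differentiating \eqref{eqv} once and twice gives $\cM\phi=0$ and \eqref{idS}. The chain rule then gives
\begin{equation}\label{idQ}
\cM\Big(\frac{\phi^2}v\Big)=(1-\theta X)\frac{\phi^2}v-2v^{-\theta}|Y|^2 .
\end{equation}
We subtract one half of \eqref{idQ} from \eqref{idS} and use $\phi_t=\cE(D,\partial_t)+(X-1)\phi/(2v)$. The resulting coefficient of $\phi^2/v$ is $-(\frac12-\theta)(1-\theta X)$, which is \eqref{idE}. Next, we sum \eqref{idQ} over $\phi=\partial_iv$ and apply the product rule to $P=v^{-\theta}|\nabla v|^2/v$, noting that $\cP v^{-\theta}=\theta v^{-\theta}(1-(c+1+\theta)P)$. With $E=\Gamma+\theta P\,n\otimes n$, we get
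$$
\cM P=(1-\theta X)P-2|E|^2+\theta P\big(1-(c+1+\theta)P\big)+2\theta P(2E_{nn}+P).
$$
Since $c=1+\alpha+\theta$, this is \eqref{idP}.
\end{proof}

\subsection{Some preparatory results}

We use the following standard facts \cite{S4,VPME,DiB}. A non-negative, bounded and uniformly continuous datum gives a unique maximal bounded weak solution. Solutions obey the comparison principle, preserve positivity, and are smooth where they are positive for $t>0$. Uniformly bounded solutions to the porous medium equation with uniformly bounded sources are locally equicontinuous, up to $t=0$ if their data are equicontinuous.

Applying equicontinuity and uniqueness to translates, we see that $\mathcal X$ is invariant, and that solutions depend continuously on the data in the uniform norm on compact subintervals of $[0,T)$. In particular, comparisons with smooth barriers can be justified by adding a small constant to the datum. We set $M(t)=\min_xv(x,t)$. Comparison with spatially constant solutions gives $M(t)\leq T-t$.

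We call $u_0\in\mathcal X$ \emph{regular} if it is smooth and positive, and all derivatives of $\ln u_0$ of positive order tend to zero at infinity. Every element of $\mathcal X$ is a uniform limit of regular data lying above it: take a smooth majorant in a large ball and attach a sufficiently slowly decreasing radial tail. For regular $u_0$ we set $\ell=u_0^{(m-1)/2}$, and we call $\ell^{|j|}\partial_x^j\partial_t^k$, $|j|+k\geq1$, the \emph{scaled derivatives}.

\begin{lemma}\label{lem.reg}
Let $u_0$ be regular, let $\phi\equiv1$ or $\phi\in C_c^\infty(\real^N)$, and let $u(x,t;h)$ be the solution with datum $e^{h\phi}u_0$ and maximal time $T(h)$. Then $u$ is smooth in $(x,t,h)$. Uniformly on compact subsets of $\{0\leq t<T(h)\}$, the quotient $u/u_0$ lies between positive constants, and the scaled derivatives of $\ln u$ tend to zero as $|x|\to\infty$. If $\phi\equiv1$, then $u_h>0$. If $\phi\in C_c^\infty$, then $u_h/u$ and $u_{hh}/u$ tend to zero as $|x|\to\infty$.
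\end{lemma}

\begin{proof}
The function $U=u^m$ solves $U_t=v^{-\theta}\Delta U+\mu v^{-1}U$, whose coefficients are bounded. Since $|\Delta u_0^m|\leq\bC u_0^m$, multiples of $e^{\pm\bC t}u_0^m$ are barriers. Hence the functions $u(x_1+\ell(x_1)x,t)/u_0(x_1)$ solve uniformly parabolic equations and are bounded in $C^\infty_{\rm loc}$ up to $t=0$. As $|x_1|\to\infty$, their data tend to a constant and their sources tend to zero, so they converge smoothly to a constant. In particular $u_t/u$ is bounded, and the difference of two functions $U$ solves a linear equation with bounded coefficients. The remaining statements follow by applying the same barriers, Schauder estimates and limit argument to difference quotients in $h$, together with the strong maximum principle.
\end{proof}

\section{Almost flat blow-up. Stability}\label{sec.flat}

We say that a point $(x_0,t_0)$ is \emph{$\delta$-flat} if the rescaling \eqref{scal} with $\lambda=v(x_0,t_0)$ is within distance $\delta$ of the function $1-t$ in $C^4(\overline{B_1}\times[-1,0])$. At such a point,
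\begin{equation}\label{flat}
|X|\leq\delta, \qquad P\leq\delta^2, \qquad |\nabla v^\beta|\leq\delta, \qquad |D^2v|\leq\delta v^\theta, \qquad v|v_{tt}|\leq\delta .
\end{equation}
By a solution on $[-\tau,0]$ we mean one for which $u$ is bounded on $\real^N\times[-\tau,0]$.

\begin{lemma}[Harnack inequality]\label{lem.harnack}
Let $\lambda,L,\tau>0$ and let $K\subset\real^N\times(-\tau,0)$ be compact. There is $C$ such that, for $p$ large, every solution on $[-\tau,0]$ with $v\geq\lambda$ and $v(0,0)\leq L$ satisfies $v\leq C$ on $K$ and $\alpha P(0,0)=o(1)$.
\end{lemma}

\begin{proof}
We have $w\leq\lambda^{-\alpha}=1+o(1)$ and $w(0,0)=1+o(1)$, and the source $\alpha w^p$ in \eqref{eqz} is $o(1)$. Any limit of such functions as $p\to\infty$ solves the porous medium equation and attains its maximum $1$ at $(0,0)$. By the strong maximum principle it equals $1$. Thus $w\to1$ locally uniformly in $\real^N\times(-\tau,0]$.

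The equation for $z$ in \eqref{eqz} is therefore locally uniformly parabolic, with a bounded source. The Krylov-Safonov Harnack inequality \cite[Chapter VII]{Li}, applied to $z-Z(\lambda)\geq0$, bounds $z$ on $K$. Since $\mu\to0$, it also bounds $v$.

The source $\alpha w^p$ is a uniformly Lipschitz function of $w\leq\lambda^{-\alpha}$, so Schauder estimates give $D^2w=o(1)$ locally. The function $\lambda^{-\alpha}-w(\cdot,0)$ is non-negative and is $O(\alpha)$ at the origin. Taylor's formula then gives $|\nabla w(0,0)|^2=o(\alpha)$, that is, $\alpha P(0,0)=o(1)$.
\end{proof}

The next criterion is a counterpart of the nondegeneracy theorem in \cite{GK89}.

\begin{lemma}[Regularity criterion]\label{lem.eps}
There is $L\geq2$ such that, for $p$ large and any $\tau>0$, a solution on $[-4\tau,0]$ with $v\geq|t|/2$ and $v(0,-2\tau)\geq L\tau$ satisfies $v\geq\tau/16$ on $B_{\tau^\beta}\times[-\tau,0]$.
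\end{lemma}

\begin{proof}
By scaling, let $\tau=1$. We may assume $\beta\geq1/4$ and $c\leq2$. With $R=16N+300$ and $\langle x\rangle=(1+|x|^2)^{1/2}$, set
$$
\underline v=\frac{|t|}4+\xi_+^{1/\beta}, \qquad \xi=2+R|t|^\beta-\langle x\rangle .
$$
If $v(x_1,-1)\leq\underline v(x_1,-1)$ at some point, then $|x_1|\leq R+2$, and Lemma \ref{lem.harnack} bounds $v(0,-2)$. So, for $L$ large, $v>\underline v$ at $t=-1$.

Assume that there is a first contact point with $t\in(-1,0)$. There $\xi^{1/\beta}\geq|t|/4$, so $r=\xi|t|^{-\beta}\geq\max\{\xi,1/2\}$ and
$$
v_t\leq\underline v_t\leq-Rr^{1/\beta-1}\leq-\frac{Rr}4 .
$$
On the other hand, \eqref{eqv} and $\underline v^{-\theta}\leq\xi^{2-1/\beta}$ give
$$
v_t\geq-1+\underline v^{-\theta}\Big(\Delta\underline v-c\frac{|\nabla\underline v|^2}{\underline v}\Big)\geq-33-4N\xi\geq-(66+4N)r .
$$
This is a contradiction. Hence $v\geq\underline v\geq1/16$ on $B_1\times[-1,0]$.
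\end{proof}

\begin{lemma}\label{lem.liou}
For every $\delta>0$ there is $\ep\in(0,1/2)$ with the following property. For each large $p$ there is $\tau_0$ such that, if $v$ is a solution on $[-\tau_0,0]$ with $v(0,0)=1$ and $v\geq(1-\ep)|t|$, then $(0,0)$ is $\delta$-flat.
\end{lemma}

\begin{proof}
Otherwise there are $p_j\to\infty$, $\ep_j\to0$ and counterexamples $v_j$ on $[-\tau_j,0]$, where $\tau_j$ can be taken as large as we wish in terms of $p_j$. We use the self-similar variables centered at $(0,0)$.

\medskip

\noindent \textbf{Step 1. Growth estimates.} Fix $\tau>0$ and suppose that $v_j(0,t)\leq L|t|$ for $\tau/2\leq|t|\leq\tau_j/2$. We claim that, for $j$ large,
\begin{equation}\label{growth}
\begin{split}
\zeta_j&\leq C(1+|y|^2) \qquad\qquad\ \ {\rm for} \ \tau\leq|t|\leq\sqrt{\tau_j},\\
Z(v_j/\tau)&\leq C(1+\tau^{-2\beta}|x|^2) \qquad {\rm for} \ |t|\leq\tau,
\end{split}
\end{equation}
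with $C$ independent of $\tau$. Lemma \ref{lem.harnack}, applied at the scale $|t|$, gives $\zeta_j\leq C$ for $|y|^2\leq4N$ and $\tau\leq|t|\leq\tau_j/2$. We also have $V_j^{-\theta}\leq2$, $g\leq1$ and $\zeta_j\leq1/\mu$. With $s_j=-\ln(\tau_j/2)$, the function
$$
\big(C+\mu^{-1}e^{-(s-s_j)/4}\big)|y|^2
$$
is therefore an upper barrier for \eqref{eqzeta} in $\{|y|^2\geq4N\}$. This gives the first estimate if $\tau_j\geq\mu^{-9}$. For the second one, rescale to $\tau=1$. Then $z_t\leq v^{-\theta}\Delta z$ with $v^{-\theta}\leq2|t|^{-\theta}$, and we compare with $C\big(1+|x|^2+8N(1-|t|^{2\beta})\big)$.

\medskip

\noindent \textbf{Step 2. The limit is independent of $x$.} Since $v_j(0,0)=1$, Lemma \ref{lem.eps} shows that Step 1 applies with $\tau=100$. Along a subsequence, $z_j$ converges locally smoothly in $\{t<0\}$ to a solution of
$$
z_t=\Delta z-e^{-z}, \qquad z\geq\ln|t| .
$$
For $t\leq-100$, the function $\zeta=z-\ln|t|$ satisfies $0\leq\zeta\leq C(1+|y|^2)$. By parabolic estimates, its derivatives have polynomial bounds, uniformly as $s\to-\infty$. If $\gamma$ is the standard Gaussian measure, then
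$$
\frac d{ds}\int\zeta\,d\gamma=\int(1-e^{-\zeta})\,d\gamma .
$$
Hence $\zeta(s_k)\to0$ in $C^2_{\rm loc}$ along some sequence $s_k\to-\infty$. For a unit vector $e$ we have $(\partial_t-\Delta)z_{ee}=e^{-z}(z_{ee}-z_e^2)$. Since $e^{-z}\leq1/|t|$, the function $(|t|z_{ee})_+=\frac12(\zeta_{ee})_+$ is a subsolution to the heat equation. We estimate it by the heat kernel from the time corresponding to $s_k$ and let $k\to\infty$. This gives $z_{ee}\leq0$. Being concave and bounded below in $x$, the function $z$ does not depend on $x$. Thus $v_j\to T'-t$ for some $T'\geq0$.

\medskip

\noindent \textbf{Step 3. Convergence up to $t=0$.} If $T'=0$, then Step 1 applies with every $\tau>0$. Evaluating \eqref{growth} at $(0,0)$ gives $\ln(1/\tau)\leq C$, which is false for small $\tau$. So $T'>0$. Lemma \ref{lem.eps} with $\tau=T'/L$ bounds $v_j$ from below on compact sets up to $t=0$, and \eqref{growth} bounds it from above. The convergence is thus smooth up to $t=0$, and $T'=1$. This contradicts the choice of $v_j$.
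\end{proof}

Let $\ep_0$ be the value of $\ep$ given by Lemma \ref{lem.liou} for $\delta=1/10$. The conclusion improves by itself.

\begin{lemma}\label{lem.improve}
Lemma \ref{lem.liou} holds with $\ep=\ep_0$ for every $\delta>0$.
\end{lemma}

\begin{proof}
Take counterexamples $v_j$ with $p_j\to\infty$. If $\tau_j$ is large enough, Lemma \ref{lem.liou} shows that all points with $v_j\leq j$ and $|t|\leq j$ are $\frac1{10}$-flat. By \eqref{flat}, a subsequence converges locally smoothly in $\{t<0\}$, and up to $t=0$ for $|x|<2$. The limit $v$ solves \eqref{eqv} with $\theta=0$, $c=1$, and all its points are $\frac1{10}$-flat.

Let $\Lambda<\infty$ be the supremum of the scale invariant quotient $\cE(\partial_e,\partial_e)/|v_t|$ over all points and unit vectors $e$. Rescaling along a maximizing sequence, we obtain a solution in a backward cylinder for which $\cE(\partial_e,\partial_e)+\Lambda v_t\leq0$, with equality at the top center. At that point $\cM\cE(\partial_e,\partial_e)\geq0$. Then \eqref{idE} forces $v_e=0$ and $\nabla v_e=0$ there, whence $\Lambda=0$. Therefore $\sqrt v$ is concave and positive in $\real^N$, hence independent of $x$. So $v=1-t$, a contradiction.
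\end{proof}

We now fix $\delta=\delta(p)=o(1)$ and $\tau_0=\tau_0(p)$ for which Lemma \ref{lem.improve} holds. We define the set of \emph{almost flat} data by
$$
\mathcal F=\Big\{u_0\in\mathcal B:\ \liminf_{t\to T}\frac{M(t)}{T-t}>1-\ep_0\Big\}.
$$

\begin{proposition}\label{prop.open}
The set $\mathcal F$ is open in $\mathcal X$, and $T$ is continuous on it. Each $u_0\in\mathcal F$ has a neighborhood $\mathcal N$ and a number $v_1>0$ such that, for all data in $\mathcal N$, every point with $v\leq v_1$ is $\delta$-flat.
\end{proposition}

\begin{proof}
Since $M(t)\to0$, Lemma \ref{lem.improve} gives $t_1\in(0,T)$ such that the minimum points of $v(\cdot,t)$ are $\delta$-flat for $t\geq t_1$. Choose $t_2\in(t_1,T)$ with $\tau_0M(t_2)<t_2-t_1$. Any sufficiently close solution $\tilde v$ satisfies $\tau_0\tilde M(t_2)<t_2-t_1$, and
\begin{equation}\label{boot}
\tilde v_t<-1+\ep_0 \quad \hbox{at all minimum points of } \tilde v(\cdot,t)
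\end{equation}
for $t\in[t_1,t_2]$.

Suppose that \eqref{boot} fails for the first time at $t^*<\tilde T$. Then $\tilde M'\leq-1+\ep_0$ a.e. in $[t_1,t^*]$. Hence $\tilde v\geq(1-\ep_0)(t^*-t)$ on this interval, and $\tau_0\tilde M(t^*)<t^*-t_1$. By Lemma \ref{lem.improve}, the minimum points at time $t^*$ are $\delta$-flat. This is a contradiction, as $\delta<\ep_0$.

So \eqref{boot} holds up to $\tilde T$, and $t_2<\tilde T\leq t_2+2\tilde M(t_2)$. Since $t_2$ can be arbitrarily close to $T$, the blow-up time is continuous. Lemma \ref{lem.improve} now shows that all points with $t\geq t_2$ and $\tau_0\tilde v\leq t_2-t_1$ are $\delta$-flat. In particular $\tilde M(t)\geq(1-\delta)(\tilde T-t)$ for $t\geq t_2$, so the new datum lies in $\mathcal F$. It remains to take $v_1$ smaller than $(t_2-t_1)/\tau_0$ and than $\frac12\min_{[0,t_2]}M$.
\end{proof}

\noindent \textbf{Remark.} By \eqref{flat}, for data in $\mathcal N$ the function $\min\{v,v_1\}$ is non-increasing in $t$ and uniformly Lipschitz in $(x,t)$. It thus extends to $t=T$, and its final value depends continuously on the datum in the uniform norm. After shrinking $\mathcal N$, the sets $\{v(\cdot,t)\leq v_1/2\}$ lie in a fixed ball. The blow-up points are the zeros of $v(\cdot,T)$, and they form a non-empty compact set.

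\section{Density of almost flat blow-up}\label{sec.dense}

\begin{proposition}\label{prop.dense}
For $p$ large, $\mathcal F$ is dense in $\mathcal B$.
\end{proposition}

\begin{proof}
By comparison, regular data are dense in $\mathcal B$. For such a datum, $h\mapsto T(h)=T(e^hu_0)$ is finite and non-increasing for $h\geq0$, hence differentiable almost everywhere. It is thus enough to prove that a regular $u_0\in\mathcal B$ belongs to $\mathcal F$ whenever
\begin{equation}\label{lip}
T(h)\geq T(0)-\Lambda h>0, \qquad 0\leq h\leq h_0,
\end{equation}
for some $\Lambda,h_0>0$. In this proof we set
$$
d=T(0)-\Lambda h-t, \qquad V=\frac vd, \qquad \kappa=\frac\alpha{2N}, \qquad \nu=\frac{\alpha\kappa}{N},
$$
and we work in $\{d>0\}$, where the solutions exist by \eqref{lip}. For $\eta\in(0,1)$, let
$$
G_\eta=v_t+\eta+\alpha P-\kappa V=\Theta-(1-\eta)-\kappa V .
$$
Lemma \ref{lem.id} gives $\cP V=V(cP-1+V)$ and $\cM V=V(V-1+\theta X)$. Hence
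$$
\cM G_\eta=\eta(\theta X-cP)+\alpha(1+\theta-\theta\Theta)P-2\alpha|\Gamma|^2+\kappa V(1-V)-\kappa\theta VX .
$$
We have $X\leq\Theta$ and $|\Gamma|^2\geq\Theta^2/N$. Where $\Theta\geq\kappa V$, we also have $-\kappa\theta VX\leq\alpha\theta\Theta P$. At those points,
\begin{equation}\label{MG}
\cM G_\eta\leq\frac\alpha N\Big[N(m-1)\eta\,\Theta-2\Theta^2+\frac{V(1-V)}2\Big]-(\eta-2\alpha)P .
\end{equation}

\noindent \textbf{Step 1. A lower bound independent of $p$.} Let
$$
\eta=\eta_1=\min\Big\{\frac12,\frac1{4N(m-1)}\Big\}, \qquad G=G_\eta,
$$
and let $p$ be so large that $2\alpha\leq\eta_1$. On $\{G>0\}$ we have $\Theta>\frac12+\kappa V$ and $G\leq\Theta$. So \eqref{MG} gives
\begin{equation}\label{MG2}
\cM G\leq-\frac\alpha N\Theta^2\leq-\nu VG \qquad {\rm on} \ \{G>0\},
\end{equation}
that is, $\cM(d^{-\nu}G)\leq0$ there. By Lemma \ref{lem.reg}, $v_t/v$ and $P/v$ tend to zero as $|x|\to\infty$. Thus $G<0$ for large $|x|$, locally uniformly in $(t,h)$. Since $-v_h>0$ and $\cM v_h=0$, the maximum principle yields $G\leq-\bC d^\nu v_h$, with one constant for all $h\in[0,h_0]$. In particular,
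\begin{equation}\label{key}
v_t+\bC d^\nu v_h\leq-\eta+\kappa\frac vd .
\end{equation}
Fix $x$ and follow the curve $dh/dt=\bC d^\nu$, starting at a point with $h\leq h_0/2$ and $d$ small. Along it $d'=-1-\bC\Lambda d^\nu$, so it reaches $\{d=0\}$ before $h$ reaches $h_0$. By \eqref{key}, $(d^\kappa v)'\leq-\eta d^\kappa$ on this curve. Since $v$ remains positive, an integration gives, at the starting point,
\begin{equation}\label{lower}
v\geq\frac{\eta\,d}{(1+\kappa)(1+\bC\Lambda d^\nu)} .
\end{equation}
Consequently, there is $d_1>0$ such that $v\geq\eta_1d/2$ for $d\leq2d_1$ and $h\leq h_0/2$.

\medskip

\noindent \textbf{Step 2. The almost sharp bound.} Let $\ep=\ep_0/2$ and $\eta=1-\ep$. Choose $L>1$ and $K$, independent of $p$, such that
$$
\frac{L(L-1)}2\geq\frac{N^2(m-1)^2}4, \qquad K\Theta^2\geq N(m-1)\Theta+\frac18 \quad \hbox{for all } \Theta\geq\frac\ep2 .
$$
Let $\chi=\chi(V)$ be a smooth cut-off, equal to $1$ for $V\leq L$ and to $0$ for $V\geq2L$. In the region $d\leq d_1$, $h\leq h_0/2$, we now consider
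$$
G=G_\eta+K\alpha\chi^2P .
$$
By Step 1 and Lemma \ref{lem.harnack} at the scale $d$, we have $\alpha P=o(1)$ on $\{V\leq2L\}$. For $p$ large, it follows that $\Theta\geq\ep/2+\kappa V$ and $G\leq\Theta$ on $\{G>0\}$. Moreover,
$$
|\cP(\chi^2)|\leq C(1+P), \qquad v^{1-\theta}\nabla V\cdot\nabla P=VP\big(2\Gamma_{nn}+(1+\theta)P\big).
$$
The product rule, \eqref{idP} and Young's inequality then give, on $\{G>0\}\cap\{V\leq2L\}$,
$$
K\alpha\,\cM(\chi^2P)\leq K\alpha\big(C(1+P)P-\chi^2|\Gamma|^2\big)\leq o(1)P-\frac{K\alpha}N\chi^2\Theta^2 .
$$
Adding this to \eqref{MG}, we find on $\{G>0\}$ that
$$
\cM G\leq\frac\alpha N\Big[N(m-1)\Theta-(2+K\chi^2)\Theta^2+\frac{V(1-V)}2\Big]\leq-\frac\alpha N\Theta^2 .
$$
The last inequality follows from the choice of $K$ when $V\leq L$, and from the choice of $L$ when $V\geq L$. So \eqref{MG2} holds again. We repeat the end of Step 1, starting the maximum principle on $\{d=d_1\}$. This gives \eqref{lower} at $h=0$ with $\eta=1-\ep_0/2$. Since $\kappa=o(1)$, we conclude that $u_0\in\mathcal F$.
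\end{proof}

\section{Analysis in self-similar variables}\label{sec.profile}

\subsection{Linear analysis}

Let $\|\varphi\|=\sup_y e^{-|y|}|\varphi(y)|$. In this section and the next one, error terms in expansions of functions of $y$ are measured in this norm, unless a pointwise bound is displayed. Let $\Pi_k$ be the orthogonal projection of $L^2(\gamma)$ onto the Hermite polynomials of degree $k$. For a symmetric matrix $A$ we write $H_A=y\cdot Ay-{\rm tr}\,A$. Then
\begin{equation}\label{herm}
\Pi_1(H_A\,b\cdot y)=2Ab\cdot y, \qquad \Pi_2(H_AH_B)=2H_{AB+BA}.
\end{equation}
We consider classical solutions, bounded on bounded time intervals, of
\begin{equation}\label{lin}
\varphi_s=\beta(a\Delta\varphi-y\cdot\nabla\varphi)+q\varphi,
\end{equation}
where $0<a\leq2$, $|q|\leq3$ and
\begin{equation}\label{coef}
|a-1|+|\nabla a|+|D^2a|\leq o(\theta)(1+|y|), \qquad |q-1|\leq o(1)(1+|y|).
\end{equation}
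Two integrations by parts give, for $k\leq2$,
\begin{equation}\label{modes}
\frac d{ds}\Pi_k\varphi=(1-k\beta)\Pi_k\varphi+\Pi_k\big((q-1)\varphi\big)+o(\theta)\|\varphi\| .
\end{equation}

\begin{lemma}\label{lem.cone}
Let $\varphi$ solve \eqref{lin}.

(i) If $\|\varphi(s)\|$ is bounded for $s\in\real$, then $\varphi=\Pi_2\varphi+o(\|\varphi\|)$ for all $s$.

(ii) If $\|\varphi(s)\|\leq\bC e^{s/2}$ for $s\geq s_0$, then $\Pi_0\varphi=o(\|\varphi\|)$ for all $s\geq s_0$. If moreover $\varphi(s_0)=b_0\cdot y+o(1)$ with $|b_0|=1$, then, writing $\Pi_1\varphi=b(s)\cdot y$, we have $b(s_0+1)=e^{1/2}b_0+o(1)$ and $\varphi=b\cdot y+o(|b|)$ for all $s\geq s_0+1$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\frac12(\Delta-y\cdot\nabla)+1$. The function $\exp(C\sigma+\langle e^{-\beta\sigma}y\rangle)$ is a supersolution to \eqref{lin} in the time variable $\sigma$. So, for $\sigma$ in a bounded interval,
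\begin{equation}\label{tail}
|\varphi(y,s+\sigma)|\leq C\|\varphi(s)\|\exp\big(e^{-\beta\sigma}|y|\big).
\end{equation}
The same bound holds for $e^{\sigma\mathcal L}\varphi(s)$. Together with interior estimates, it shows that $e^{\mathcal L}$ is compact for the norm $\|\cdot\|$. Its eigenfunctions lie in $L^2(\gamma)$, so they are Hermite polynomials, with eigenvalues $e^{1-k/2}$. Let $\Pi_-=I-\Pi_0-\Pi_1-\Pi_2$ and fix $\sigma_0\geq2$ with $\|e^{\sigma_0\mathcal L}\Pi_-\|\leq1/2$.

We claim that
\begin{equation}\label{close}
\|\varphi(s+\sigma)-e^{\sigma\mathcal L}\varphi(s)\|\leq\omega\|\varphi(s)\|, \qquad 1\leq\sigma\leq\sigma_0+1,
\end{equation}
with $\omega=o(1)$. Indeed, let $p\to\infty$ with $\|\varphi(s)\|=1$. By interior estimates, the differences subconverge locally uniformly for $\sigma>0$. By \eqref{coef} and \eqref{tail}, the limit is a distributional solution to $\partial_\sigma\psi=\mathcal L\psi$ with zero datum and at most exponential growth, so it vanishes. The region of large $|y|$ is controlled by \eqref{tail}, and the claim follows.

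For $j\in\{0,1,2\}$, let $n_j^+=\sum_{k\leq j}\|\Pi_k\varphi\|$ and $n_j^-=\sum_{j<k\leq2}\|\Pi_k\varphi\|+\|\Pi_-\varphi\|$. Set $\lambda_j=e^{\sigma_0(1-j/2)}$. By \eqref{close},
$$
n_j^+(s+\sigma_0)\geq\lambda_jn_j^+(s)-C\omega\|\varphi(s)\|, \qquad n_j^-(s+\sigma_0)\leq\frac{\lambda_j}2n_j^-(s)+C\omega\|\varphi(s)\| .
$$
Hence, for $\omega^{1/2}\leq\rho\leq\omega^{-1/2}$, the cone $\mathcal C_j(\rho)=\{n_j^-\leq\rho n_j^+\}$ is invariant under a step of length $\sigma_0$. In this cone, each step multiplies $n_j^+$ by at least $\lambda_j-o(1)$.

In case (i), a non-zero $\varphi(s)$ cannot lie in $\mathcal C_1(\omega^{-1/2})$, since it would then grow exponentially. If $\varphi(s)\notin\mathcal C_2(\omega^{1/2})$, the same is true at all previous steps. At each of them $n_2^-$ is multiplied by at most $3/4$, so $n_2^-$ is unbounded as $s\to-\infty$, which is impossible. This proves (i).

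In case (ii), the growth bound prevents a non-zero $\varphi(s)$ from lying in $\mathcal C_0(\omega^{-1/2})$. Under the additional assumption, \eqref{close} shows that $\varphi(s)\in\mathcal C_1(\rho)$, with $\rho=o(1)$, for $1\leq s-s_0\leq\sigma_0+1$. The invariance of this cone completes the proof.
\end{proof}

\subsection{The limit solutions and the profile}

Let $\mathcal A$ be the set of smooth positive solutions to \eqref{eqv} in $\real^N\times(-\infty,0)$ such that all points are $\delta$-flat and $v(0,t)\to0$ as $t\to0$. In the self-similar variables centered at $(0,0)$, \eqref{flat} gives
\begin{equation}\label{Abounds}
V\geq1-\delta, \qquad |\ln V|+|\zeta|\leq C\delta(1+|y|), \qquad |\nabla V|+|D^2V|\leq C\delta V .
\end{equation}
The set $\mathcal A$ is compact in $C^\infty_{\rm loc}$, and it is invariant under rotations and under translations in $s$. For each element we define a symmetric matrix $A(s)$ by $\Pi_2\zeta=\frac\theta2H_A$.

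\begin{lemma}[Riccati equation]\label{lem.ric}
Every element of $\mathcal A$ satisfies
\begin{equation}\label{ric}
\zeta=\frac\theta2H_A+o(\theta), \qquad A'=\theta\big(A-A^2+o(1)\big), \qquad -o(1)\leq A\leq1+o(1).
\end{equation}
At most one element of $\mathcal A$ satisfies $A(s)\geq1/5$ for all $s\in\real$.
\end{lemma}

\begin{proof}
For two elements of $\mathcal A$, the difference $\varphi=\zeta_1-\zeta_2$ solves \eqref{lin} with $a=a_1$, where $a_i=V_i^{-\theta}=(1-\mu\zeta_i)^{1-1/m}$, and
$$
q=\frac{g(\zeta_1)-g(\zeta_2)}{\zeta_1-\zeta_2}+\beta\,\frac{a_1-a_2}{\zeta_1-\zeta_2}\,\Delta\zeta_2 .
$$
Since $|a_1-a_2|\leq\mu a_2V_2^\mu|\varphi|$, the last term is bounded by $\mu|X_2|/V_2=o(\theta)$. Moreover, $g'=c/V-\mu$, $g''=-cV^{\mu-1}$ and $|g'''|\leq C$. Hence \eqref{coef} holds by \eqref{Abounds}, and, pointwise,
\begin{equation}\label{qexp}
q=1-\frac c2(\zeta_1+\zeta_2)+O(\zeta_1^2+\zeta_2^2)+o(\theta).
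\end{equation}

First take $\zeta_2=0$, which corresponds to $v=|t|$. Lemma \ref{lem.cone}(i) gives $\zeta=\frac\theta2H_A+o(\theta|A|)$, and $\theta|A|=o(1)$ by \eqref{Abounds}. Then \eqref{herm}, \eqref{modes} and \eqref{qexp} yield
$$
A'=\theta(A-A^2)+o(\theta)\big(|A|+|A|^2\big).
$$
Let $K$ be the maximum over $\mathcal A$ of the operator norm of $A(0)$. Let $\lambda$ be either the largest or the smallest eigenvalue attained by $A(0)$ on $\mathcal A$, with unit eigenvector $e$. Translation invariance in $s$ gives $e\cdot A'(0)e=0$, so $\lambda-\lambda^2=o(K+K^2)$. One of these two eigenvalues has modulus $K$, whence $K\leq2$. Both are then within $o(1)$ of $\{0,1\}$, and \eqref{ric} follows.

If $A\geq1/5$ for all $s$, we apply the same argument to the smallest eigenvalue on the closure of the translates of this solution. It gives $A=I+o(1)$. For two such solutions, write $\Pi_2(\zeta_1-\zeta_2)=H_B$. By \eqref{qexp}, $q-1=-\frac\theta2H_I$ up to a pointwise error $o(\theta)e^{2|y|}$. So Lemma \ref{lem.cone}(i), \eqref{herm} and \eqref{modes} give
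$$
B'=\theta B-2\theta B+o(\theta)|B| .
$$
Since $B$ is bounded as $s\to-\infty$, it vanishes. Then $\zeta_1=\zeta_2$ by Lemma \ref{lem.cone}(i).
\end{proof}

From now on we define $A(s)$ by $\Pi_2(\zeta\mathbf 1_{\{|y|\leq1/\theta\}})=\frac\theta2H_A$, so that $A$ and $A'$ are continuous under local smooth convergence. On $\mathcal A$ we have $|\zeta|+|\zeta_s|\leq C(1+|y|)$, so this changes $A$ and $A'$ only by $o(\theta)$.

\begin{lemma}\label{lem.alt}
Let $\mathcal N$ be as in Proposition \ref{prop.open}. There is $s_1$ such that \eqref{ric} holds for $s\geq s_1$, for every datum in $\mathcal N$ and at each of its blow-up points. Moreover, one of the following alternatives holds.

(I) $A(s)\geq1/4$ for some $s\geq s_1$. This inequality then persists, and $V(s)$ converges locally smoothly to a stationary, radially symmetric element $V_*$ of $\mathcal A$, which depends only on $m$, $N$ and $p$.

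(II) For all large $s$, each eigenvalue of $A(s)$ is $o(1)$ or $1+o(1)$, and the smallest one is $o(1)$.
\end{lemma}

\begin{proof}
Take any sequence of data in $\mathcal N$, of their blow-up points, and of scales $\lambda\to0$. By \eqref{flat}, the rescalings \eqref{scal} centered at these points and at the blow-up times subconverge locally smoothly to an element of $\mathcal A$. Since $|\zeta|\leq1/\mu$ for large $s$, the functions $\zeta$ also converge in the norm $\|\cdot\|$. This gives $s_1$.

The ordered eigenvalues of $A$ are Lipschitz functions satisfying $\lambda_i'=\theta(\lambda_i-\lambda_i^2+o(1))$ a.e. For a suitable $\omega=o(1)$, they increase at a definite rate while in $[\omega,1-\omega]$. So each of them either remains below $\omega$ or eventually remains above $1-\omega$. This proves the dichotomy and the persistence of $A\geq1/4$. In case (I), every limit as $s\to\infty$ is the unique element described in Lemma \ref{lem.ric}. By uniqueness, it is invariant under rotations and under translations in $s$.
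\end{proof}

\section{Proof of Theorem \ref{th.1}}\label{sec.main}

We need two more lemmas. In both, $u_0\in\mathcal F$ is regular, $\phi\in C_c^\infty(\real^N)$, and $v(x,t;h)$ is the solution with datum $e^{h\phi}u_0$ and blow-up time $T(h)$. We write $T=T(0)$.

\begin{lemma}[Concavity estimate]\label{lem.conc}
Assume that $T(h)\geq T+kh-\bC h^2$ for some $k\in\real$ and all small $|h|$. Then, at $h=0$,
\begin{equation}\label{half}
|v_h+kv_t|\leq\frac{\bC\,v}{\sqrt{T-t}} \qquad {\rm in} \ \real^N\times[0,T).
\end{equation}
\end{lemma}

\begin{proof}
We take $|h|$ so small that all data lie in the set $\mathcal N$ of Proposition \ref{prop.open}. All the bounds below are uniform in $h$ and in $t<T(h)$.

\medskip

\noindent \textbf{Step 1. The outer region.} On compact sets, $u$ is bounded below by the positive solution to the porous medium equation with the same datum. Outside a fixed ball, $u$ is bounded, and the barriers in the proof of Lemma \ref{lem.reg} apply. Hence $u/u_0$ lies between positive constants on $\{v\geq v_1/16\}$. By \eqref{flat}, this set contains a fixed neighborhood of $\{v\geq v_1/8\}$. Parabolic estimates then show that
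\begin{equation}\label{outer}
\hbox{the scaled derivatives of } \ln v \hbox{ are bounded on } \{v\geq v_1/8\}.
\end{equation}

\noindent \textbf{Step 2. A comparison function.} Let $\chi=\chi(v)$ be a smooth cut-off, equal to $1$ for $v\leq v_1/4$ and to $0$ for $v\geq v_1/2$. Set
$$
J=-\chi v_t+(1-\chi)v>0 .
$$
Then $\cM J=0$ on $\{v<v_1/4\}$. Elsewhere $|\cM J|\leq\bC vJ$, by \eqref{outer} and the identity $\cM v=(\theta X-1)v$. Thus $\cM(e^{\bC t}J)\geq vJ$ for $\bC$ large. By the maximum principle, we have $S\leq\bC J$ for any smooth function $S$ such that $\cM S\leq\bC vJ$, $S/v$ is bounded at $t=0$, and $S/v\to0$ as $|x|\to\infty$.

Taking $S=\pm v_h$ gives $|v_h|\leq\bC J$. Schauder estimates for $\cM v_h=0$ then bound $v_h/v$ and its scaled derivatives on $\{v\geq v_1/4\}$.

\medskip

\noindent \textbf{Step 3. Second derivatives.} On $\{v\leq v_1\}$, \eqref{flat} gives $\cE(\partial_t,\partial_t)\leq-1/(4v)$. There we can define the smooth function
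$$
\cE^*=\max_{r\in\real}\cE(\partial_h+r\partial_t,\partial_h+r\partial_t)=\cE(\partial_h,\partial_h)-\frac{\cE(\partial_h,\partial_t)^2}{\cE(\partial_t,\partial_t)} .
$$
Fix a point, and let $D=\partial_h+r\partial_t$ with the constant $r$ that is optimal at this point. Then $\cE(D,\partial_t)=0$ at this point, and $\cE^*-\cE(D,D)$ has a zero minimum there. So \eqref{idE} gives
$$
\cM\cE^*\leq\cM\cE(D,D)\leq0 .
$$
We apply Step 2 to $S=v_{hh}+\chi(\cE^*-v_{hh})$. It equals $\cE^*$ on $\{v\leq v_1/4\}$. Elsewhere $\cM S\leq\bC v^2\leq\bC vJ$, by \eqref{idS} and the bounds of Steps 1 and 2. We obtain a constant $\bC_1$ such that
$$
\cE^*\leq\bC_1|v_t| \qquad {\rm on} \ \{v\leq v_1/4\}.
$$

\noindent \textbf{Step 4. Conclusion.} Only points with $v(x,t;0)<v_1/4$ remain to be considered. For such a point, set
$$
t(h)=t+kh+\bC_1h^2, \qquad F(h)=\sqrt{v(x,t(h);h)} .
$$
By the assumption on $T(h)$, the function $F$ is defined and positive for $|h|\leq\sqrt{T-t}/\bC$. As long as $F^2<v_1/4$, Step 3 gives $2FF''\leq\cE^*+2\bC_1v_t\leq0$. If we move $h$ from $0$ in the direction in which $F$ decreases, then $F$ remains concave and keeps decreasing. Its positivity forces $|F'(0)|\leq\bC F(0)/\sqrt{T-t}$, which is \eqref{half}.
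\end{proof}

\begin{lemma}\label{lem.control}
Let $\mathcal D$ be a dense linear subspace of $C_c^\infty(\real^N)$ and let $t_2\in(0,T)$. Every $\psi\in C_c^\infty(\real^N)$ is a uniform limit of functions $z_h(\cdot,t_2;0)$ with $\phi\in\mathcal D$.
\end{lemma}

\begin{proof}
The function $z_h=v^{-c}v_h$ has datum $-(p-1)v(\cdot,0)^{-\mu}\phi$ and solves
\begin{equation}\label{linz}
\partial_tz_h=a\Delta z_h+\frac{c-\theta X}v\,z_h, \qquad a=v^{-\theta}.
\end{equation}
Let $\mathcal S(t,t')$ be the evolution operator of this equation. On $[0,t_2]$, Lemma \ref{lem.reg} shows that the potential is bounded, that $a$ is comparable to $\ell^2$, and that
$$
|a_t|\leq\bC a, \qquad |\nabla a|\leq\bC\sqrt a, \qquad |D^2a|\leq\bC .
$$
Therefore the equation for $\ell^{-N/2}z_h$ and its time-reversed adjoint both have the form
$$
W_t={\rm div}(a\nabla W)+b\cdot\nabla W+qW, \qquad |b|\leq\bC\sqrt a, \quad |q|\leq\bC .
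$$
Such equations have the backward uniqueness property in $L^2(\real^N)$ \cite{LM}: a solution vanishing at some time vanishes at all earlier times. Indeed, the quotient $Q=\int a|\nabla W|^2/\int W^2$ satisfies $Q'\leq\bC(1+Q)$. By duality, $\mathcal S(t',0)$ has dense range in $L^2(\ell^{-N}dx)$ for every $t'\in(0,t_2)$. The data given by $\phi\in\mathcal D$ are also dense in this space.

The local maximum estimate on balls of radius $\ell(x)$ shows that $\mathcal S(t_2,t')$ maps $L^2(\ell^{-N}dx)$ continuously into $L^\infty(\real^N)$. So $\mathcal S(t_2,t')\psi$ can be approximated uniformly. Finally, $\mathcal S(t_2,t')\psi\to\psi$ uniformly as $t'\to t_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.1}]
Let $\mathcal G$ be the set of data in $\mathcal F$ that have exactly one blow-up point and satisfy alternative (I) of Lemma \ref{lem.alt} at this point.

\medskip

\noindent \textbf{Step 1. Selection of a datum.} By Propositions \ref{prop.open} and \ref{prop.dense}, in order to prove that $\mathcal G$ is dense in $\mathcal B$ it suffices to approximate a regular datum $\tilde u_0\in\mathcal F$. Choose functions $\phi_j$, with $\|\phi_j\|_{C^j}\leq2^{-j}$, spanning a dense subspace $\mathcal D$ of $C_c^\infty(\real^N)$. For $\mathbf h=(h_j)$ in a small closed ball of the space of square summable sequences, the data $\tilde u_0\exp(\sum h_j\phi_j)$ are regular and belong to $\mathcal F$. Their blow-up time $T(\mathbf h)$ is weakly continuous on this ball. Hence $T(\mathbf h)+K|\mathbf h|^2$ attains its minimum, and for $K$ large the minimum point is interior and arbitrarily close to zero.

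Let $u_0$ be the corresponding datum. By minimality, the assumption of Lemma \ref{lem.conc} holds for every $\phi\in\mathcal D$, with some $k=k(\phi)$. We shall prove that $u_0\in\mathcal G$.

In the self-similar variables centered at any blow-up point, set
$$
\varphi=V^{-c}\,\frac{v_h+kv_t}{T-t}=(T-t)^\mu z_h+ke^sV^{-c}v_t .
$$
By \eqref{half}, $|\varphi|\leq\bC e^{s/2}$. By \eqref{linz}, $\varphi$ solves \eqref{lin} with
$$
a=V^{-\theta}, \qquad q=g'(\zeta)-\frac{\theta X}V .
$$
We check the assumptions on these coefficients for $s$ large. The bounds \eqref{Abounds} hold in a ball $|y|\leq e^{\beta s}/\bC$. On all of $\{v\leq v_1\}$, \eqref{flat} gives $|\nabla a|+|D^2a|+\theta|X|/V=o(\theta)$. On $\{v\geq v_1\}$, the same quantities tend to zero uniformly as $s\to\infty$, by \eqref{outer}. Since $V\geq1-\delta$ everywhere, the assumptions follow. In the same way, $V^{-c}v_t=-1+o(1)$ in the norm $\|\cdot\|$.

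Fix a large $s_2$ and write $k'=ke^{s_2}$. By Lemma \ref{lem.control}, given any $\psi\in C_c^\infty(\real^N)$, we can choose $\phi\in\mathcal D$ such that, at every blow-up point,
\begin{equation}\label{init}
\varphi(s_2)=\psi-k'+o(1+|k'|).
\end{equation}

\noindent \textbf{Step 2. There is only one blow-up point.} Suppose that there are two. Take $\psi$, as a function of $x$, with $|\psi|\leq1$, equal to $1$ near the first point and to $-1$ near the second one. Then take $s_2$ large. By \eqref{init}, at one of the two points $\varphi(s_2)$ equals a constant of modulus $1+|k'|$, up to an error $o(1+|k'|)$. This contradicts Lemma \ref{lem.cone}(ii).

\medskip

\noindent \textbf{Step 3. Alternative (II) does not occur.} Suppose that it does. For $s\geq s_2$, the matrix $B=\frac12I-A$ then satisfies $B^2=\frac14I+o(1)$ and, by \eqref{ric}, $B'=o(\theta)$. Let $b_0$ be a unit eigenvector for the smallest eigenvalue of $A(s_2)$, and take $\psi=b_0\cdot y+o(1)$ in \eqref{init}. The first statement of Lemma \ref{lem.cone}(ii) forces $k'=o(1)$. The second one gives $\varphi=b(s)\cdot y+o(|b|)$ for $s\geq s_2+1$, with $b\cdot Bb>0$ at $s=s_2+1$.

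By \eqref{ric}, $q-1=-\frac\theta2H_A$ up to a pointwise error $o(\theta)e^{2|y|}$. So \eqref{herm} and \eqref{modes} give
$$
b'=(1-\beta)b-\theta Ab+o(\theta|b|)=\frac12b+\theta Bb+o(\theta|b|).
$$
The function $F=e^{-s}\,b\cdot Bb$ therefore satisfies
$$
F'=\theta e^{-s}\big(2|Bb|^2+o(|b|^2)\big)=\theta e^{-s}\Big(\frac12+o(1)\Big)|b|^2\geq\frac\theta2F .
$$
Since $F(s_2+1)>0$, we get $e^{-s}|b|^2\to\infty$. This contradicts $|\varphi|\leq\bC e^{s/2}$. Hence $u_0\in\mathcal G$, and $\mathcal G$ is dense in $\mathcal B$. Large data do blow up \cite[Chapter IV]{S4}, so this also proves that $V_*$ exists.

\medskip

\noindent \textbf{Step 4. Proof of Part (a).} The solution $v_*$ corresponding to $V_*$ has the form \eqref{SSS}, and we call its profile $f_*$. By Lemma \ref{lem.ric} and its proof,
\begin{equation}\label{prof}
\zeta_*=\frac\theta2(|y|^2-N)+o(\theta).
\end{equation}
Since $(p-1)f_*(0)^{p-1}=1/V_*(0)$, this gives \eqref{f0}.

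By elliptic estimates, \eqref{prof} holds in $C^2_{\rm loc}$. So, with $r=|y|$, we have $\zeta_*'>0$ on $(0,R]$ for any fixed $R$ and $p$ large. The bounded function $\varphi=\zeta_*'$ solves
$$
\beta V_*^{-\theta}\Big(\varphi''+\frac{N-1}r\varphi'-\frac{N-1}{r^2}\varphi\Big)-\beta r\varphi'+(q-\beta)\varphi=0, \qquad |q|\leq3 .
$$
For $R=R(N)$ large, $e^r$ is a strict supersolution on $[R,\infty)$. Hence $e^{-r}\varphi$ has no negative minimum there, and $\varphi>0$ by the strong maximum principle. Thus $f_*$ is strictly decreasing.

Since $|\partial_tv_*|\leq2$, the solution $v_*$ has a trace at $t=0$. By self-similarity, this trace is $C_0|x|^{1/\beta}$. If $C_0=0$, all spatial translates of $v_*$ belong to $\mathcal A$. Then \eqref{ric} at $y=0$ gives $|\zeta_*|\leq N\theta$ everywhere, which contradicts \eqref{prof} at $|y|^2=4N$. So $C_0>0$, which is the stated decay of $f_*$.

By \eqref{flat}, $C_0^\beta\leq\delta$. For $N\geq3$, the singular steady state of \eqref{eqv} is $C_s|x|^{1/\beta}$, with $C_s^{2\beta}=\beta^2/(N\beta-1-\alpha)$. So $C_0<C_s$ for $p$ large, that is, $C_*>c_s$.

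\medskip

\noindent \textbf{Step 5. End of the proof of Part (b).} Let $u_0\in\mathcal G$. As $\lambda\to0$, the rescalings \eqref{scal} centered at $(x_0,T)$ converge to $v_*$. By \eqref{flat}, the convergence is locally uniform up to $t=0$. Since $v_*$ is positive on the compact set $\{|x|^{1/\beta}+|t|=1,\ t\leq0\}$, we obtain \eqref{main}. The Remark after Proposition \ref{prop.open} shows that $u$ is bounded away from $x_0$. The two consequences of \eqref{main} in the statement follow.

It remains to show that $\mathcal G$ is open. Let $u_{0,j}\to u_0$ in $\mathcal X$. For $j$ large these data lie in $\mathcal N$. By Proposition \ref{prop.open} and the same Remark, $T_j\to T$ and all their blow-up points tend to $x_0$. Fix $s\geq s_1$ such that $A(s)\geq1/2$ for $u_0$. For $j$ large, we have $A_j(s)\geq1/4$ at every blow-up point of $u_j$, so alternative (I) holds at all of them.

Suppose that infinitely many $u_j$ have two distinct blow-up points $x_j$ and $x_j'$. Rescale by $\lambda_j=|x_j-x_j'|^{1/\beta}\to0$ around each of them. Along a subsequence, both limits belong to $\mathcal A$ and satisfy $A\geq1/4$ for all times, so both equal $v_*$. They differ by a translation by a unit vector. This is impossible, since $v_*$ is strictly increasing in $|x|$. Therefore $u_{0,j}\in\mathcal G$ for $j$ large, and the proof is complete.
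\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
D. G. Aronson and Ph. B\'enilan, \emph{R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\real^N$}, C. R. Acad. Sci. Paris S\'er. A-B, \textbf{288} (1979), 103-105.

\bibitem{BCG}
C. J. Budd, G. J. Collins and V. A. Galaktionov, \emph{An asymptotic and numerical description of self-similar blow-up in quasilinear parabolic equations}, J. Comput. Appl. Math., \textbf{97} (1998), 51-80.

\bibitem{CCMS}
O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math., \textbf{237} (2024), 121-220.

\bibitem{Co17}
C. Collot, \emph{Nonradial type II blow up for the energy-supercritical semilinear heat equation}, Anal. PDE, \textbf{10} (2017), 127-252.

\bibitem{CdPE}
C. Cort\'azar, M. del Pino and M. Elgueta, \emph{Uniqueness and stability of regional blow-up in a porous-medium equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, \textbf{19} (2002), 927-960.

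\bibitem{dPMWZ}
M. del Pino, M. Musso, J. Wei and Y. Zhou, \emph{Collapsing-tube type II blow-up for the energy-supercritical heat equation}, arXiv:2607.16733.

\bibitem{DiB}
E. DiBenedetto, \emph{Continuity of weak solutions to a general porous medium equation}, Indiana Univ. Math. J., \textbf{32} (1983), 83-118.

\bibitem{FMZ}
C. Fermanian Kammerer, F. Merle and H. Zaag, \emph{Stability of the blow-up profile of non-linear heat equations from the dynamical system point of view}, Math. Ann., \textbf{317} (2000), 347-387.

\bibitem{FK}
S. Filippas and R. V. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math., \textbf{45} (1992), 821-869.

\bibitem{FM}
A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J., \textbf{34} (1985), 425-447.

\bibitem{Ga95}
V. A. Galaktionov, \emph{On asymptotic self-similar behaviour for a quasilinear heat equation: single point blow-up}, SIAM J. Math. Anal., \textbf{26} (1995), 675-693.

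\bibitem{GV97}
V. A. Galaktionov and J. L. V\'azquez, \emph{Continuation of blowup solutions of nonlinear heat equations in several space dimensions}, Comm. Pure Appl. Math., \textbf{50} (1997), 1-67.

\bibitem{GK85}
Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math., \textbf{38} (1985), 297-319.

\bibitem{GK87}
Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J., \textbf{36} (1987), 1-40.

\bibitem{GK89}
Y. Giga and R. V. Kohn, \emph{Nondegeneracy of blowup for semilinear heat equations}, Comm. Pure Appl. Math., \textbf{42} (1989), 845-884.

\bibitem{HV92}
M. A. Herrero and J. J. L. Vel\'azquez, \emph{Generic behaviour of one-dimensional blow up patterns}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), \textbf{19} (1992), 381-450.

\bibitem{HV94}
M. A. Herrero and J. J. L. Vel\'azquez, \emph{Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques}, C. R. Acad. Sci. Paris S\'er. I Math., \textbf{319} (1994), 141-145.

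\bibitem{IS}
R. G. Iagar and A. S\'anchez, \emph{Existence of blow-up self-similar solutions for the supercritical quasilinear reaction-diffusion equation}, arXiv:2402.12455.

\bibitem{IS2}
R. G. Iagar and A. S\'anchez, \emph{Existence and multiplicity of blow-up profiles for a quasilinear diffusion equation with source}, arXiv:2404.10504.

\bibitem{ISS}
R. G. Iagar, A. S\'anchez and E. Sarri\'on-Pedralva, \emph{Peaking self-similar solutions and continuation after blow-up for a quasilinear Hardy-H\'enon equation}, arXiv:2610.32304.

\bibitem{Ko}
N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J., \textbf{32} (1983), 603-614.

\bibitem{Le90}
L. A. Lepin, \emph{Self-similar solutions of a semilinear heat equation} (Russian), Mat. Model., \textbf{2} (1990), 63-74.

\bibitem{Li}
G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

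\bibitem{LM}
J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand., \textbf{8} (1960), 277-286.

\bibitem{MM11}
H. Matano and F. Merle, \emph{Threshold and generic type I behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal., \textbf{261} (2011), 716-748.

\bibitem{MZ98}
F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math., \textbf{51} (1998), 139-196.

\bibitem{S4}
A. A. Samarskii, V. A. Galaktionov, S. P. Kurdyumov and A. P. Mikhailov, \emph{Blow-up in quasilinear parabolic equations}, de Gruyter Expositions in Mathematics, \textbf{19}, W. de Gruyter, Berlin, 1995.

\bibitem{VPME}
J. L. V\'azquez, \emph{The porous medium equation. Mathematical theory}, Oxford University Press, 2007.

\end{thebibliography}

\end{document}
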